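\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sg}{\varsigma}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\title{Centerpoints and a Dichotomy for Optimization\\ in the Value Oracle Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider functions $f:D^n\to[0,1]$ that are given by a value oracle and satisfy a submodular-type inequality, formally a binary fractional polymorphism $\omega$. We prove a dichotomy for every $\omega$ that forces no linear identity on the values of $f$. Either $f$ can be minimized up to an additive error $\eps$ with $\poly(n,\frac1\eps)$ queries, and in polynomial time for each fixed $\eps$, or some constant $\eps$ requires $2^{\Omega(n)}$ queries.

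For maximization, we show that every such $\omega$ has a sharp threshold: all smaller approximation ratios are attained in polynomial time, and all larger ones require $2^{\Omega(n)}$ queries. Classifications of this kind were known for explicit sums of local functions, whereas the oracle model had been studied one class at a time.

The dividing line is a centerpoint theorem. If suitable centerpoints exist, we shrink a search space as Haslebacher, Lill, Schnider, and Weber [FOCS'25] do for contraction maps. If even one is missing, we turn the obstruction into an exponential lower bound.
\end{abstract}

\section{Introduction}

A \emph{multimorphism} of a function $f:D^n\to\R$ on a finite domain $D$ is a pair of operations $\sqcap,\sqcup:D^2\to D$, applied coordinatewise, with
\[
  f(x\sqcap x')+f(x\sqcup x')\le f(x)+f(x')\qquad\text{for all }x,x'\in D^n .
\]
Minimum and maximum on $\{0,1\}$ give the submodular set functions. Other choices give bisubmodular, $k$-submodular and tree-submodular functions, and submodular functions on lattices. More generally, one may replace the pair by a probability distribution $\omega$ on binary operations, called a \emph{binary fractional polymorphism}.

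When $f$ is an explicit sum of terms of bounded arity, the role of such inequalities is well understood. Thapper and \v{Z}ivn\'y~\cite{TZ16} proved that minimization is either polynomial or NP-hard for every finite-valued constraint language, and that binary fractional polymorphisms account for all polynomial cases. Raghavendra~\cite{Rag08} characterized the best approximation ratio of every constraint satisfaction problem under the Unique Games Conjecture.

In this paper, $f$ can only be evaluated at points of our choice. Jonsson, Kuivinen, and Thapper~\cite{JKT11} raised the general problem of minimizing a function with a given multimorphism in this \emph{value oracle model}; see also~\cite{HK12,KTZ15}. Brown-Cohen and Raghavendra~\cite{BR15} asked whether polymorphisms lead to tractability here too, and gave an algorithm for fractional polymorphisms that are measure preserving and transitively symmetric. Otherwise, the literature treats individual classes, each with its own algorithm. To our knowledge, there was no classification, nor any reason to exclude complexities between polynomial and exponential.

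We obtain a classification from an idea that was developed for a different problem. Haslebacher, Lill, Schnider, and Weber~\cite{HLSW25}, building on Chen, Li, and Yannakakis~\cite{CLY25}, find fixpoints of $\ell_p$-contractions with few queries. They treat the region excluded by a query as a generalized halfspace, and prove a centerpoint theorem that makes this region large whatever the answer is. We formulate such a centerpoint theorem for each $\omega$. It holds for some $\omega$ and fails for others, and we show that this distinction determines the query complexity.

Our answer has two restrictions. It concerns minimization up to an additive error, as in~\cite{BR15}, so for exact minimization our upper bound is only pseudo-polynomial. It also assumes that $\omega$ is \emph{nondegenerate}, meaning that the functions admitting $\omega$ do not all satisfy a common nontrivial linear identity. This can be tested by linear programming, and it holds for all classes named above.

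\subsection{Results}

For every nondegenerate $\omega$, exactly one of the following holds (Theorem~\ref{thm:dichotomy}).
\begin{enumerate}
\item A randomized algorithm minimizes every $f:D^n\to[0,1]$ admitting $\omega$, up to an additive error $\eps$, with $\widetilde O(n^8/\eps^4)$ queries. If $\omega$ is rational, this is also possible in polynomial time for each fixed $\eps$.
\item For some constant $\eps>0$, every randomized algorithm for this task needs $2^{\Omega(n)}$ queries.
\end{enumerate}
In particular, subexponential algorithms for all constant accuracies imply polynomial ones. For integer values in $\{0,\dots,M\}$, exact minimization either takes $\poly(n,M)$ queries, or takes $2^{\Omega(n)}$ queries already for $M=O(n^2)$ (Corollary~\ref{cor:min}).

The same proof settles the maximization of nonnegative functions. Each nondegenerate rational $\omega$ has a number $\alpha_\omega\in[0,1]$ such that every smaller approximation ratio is attained in randomized polynomial time and every larger one needs $2^{\Omega(n)}$ queries (Corollary~\ref{cor:max}). This is an unconditional analogue of Raghavendra's theorem for the oracle model.

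The hard cases, and the number $\alpha_\omega$, are described by finite objects that we call \emph{blind spots}. Our dividing line differs from that of Thapper and \v{Z}ivn\'y: we give a class on five elements that is polynomial for explicit sums and exponential for oracles.

\subsection{Proof Techniques}

We relax $D^n$ to a product $\Pi_n$ of $n$ simplices, which is our initial search space. A \emph{probe} is a distribution $\nu$ on $D^n$ together with a rule that turns the values of $f$ into a halfspace of $\Pi_n$. The rule must guarantee that no point of $D^n$ in this halfspace is better than an average sample from $\nu$. A probe is a \emph{centerpoint} for $\mu\in\Pi_n$ if the boundary of the halfspace passes through $\mu$ for every $f$. A centerpoint for the centroid of the search space therefore discards a constant fraction of it. A small neighborhood of the optimum survives until $\nu$ is nearly optimal, which bounds the number of rounds.

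The rule may involve all values of $f$. However, nondegeneracy forces its coefficients to have polynomially bounded total size, so the halfspace can be estimated by sampling.

Being a centerpoint is a linear condition. If no probe satisfies it, separation yields a blind spot. Informally, this is a random function $f$ on $D^k$ with a planted solution $y$ that beats every fixed point on average, although no single coordinate of $y$ affects the expectation of $f$. We replace each of the $k$ variables by many copies and hide a solution among them. The resulting function reveals nothing about this solution to first order. We remove the higher orders with a slowly varying cutoff. The main work is to show that, for an arbitrary $\omega$, the cutoff violates the defining inequality so little that a small multiple of one fixed function repairs it.

\subsection{Discussion}

\paragraph{Comparison to Haslebacher, Lill, Schnider, and Weber~\cite{HLSW25}.}
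Our algorithm follows their plan: problem-specific halfspaces, a centerpoint that is good for all answers, a surviving neighborhood of the solution, and rounding to a grid. Their centerpoints always exist, by Brouwer's theorem. Ours are governed by linear programming duality, and their absence is what gives the lower bound.

\paragraph{Comparison to the Symmetry Gap.}
Copying variables, smoothing near the diagonal, and adding a strictly submodular term are ideas of Feige, Mirrokni, and Vondr\'ak~\cite{FMV11} and of Vondr\'ak~\cite{Von13}. They start from a set function that is invariant under a group. A blind spot needs no group, our smoothing works for every nondegenerate $\omega$, and we prove that this method of showing hardness is complete.

\paragraph{Open Questions.}
We do not know whether it is decidable which case applies to a given $\omega$, or whether $\alpha_\omega$ is computable. We also do not know whether the first case always admits exact algorithms with $\poly(n)$ queries, or running time polynomial in $\frac1\eps$. Finally, our smoothing uses that $\omega$ is binary, and it does not preserve linear identities. Higher arities and degenerate $\omega$ thus remain open.

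\subsection{Further Related Work}

\paragraph{Minimization.}
Polynomial oracle algorithms are known for submodular~\cite{GLS88} and bisubmodular functions~\cite{FI05}, for strongly tree-submodular functions on binary trees~\cite{Kol11}, and for several families of lattices, including the pentagon~\cite{KL08} and diamonds~\cite{Kui11,FKMTT22}. For these classes they are stronger than ours, since they are exact.

\paragraph{Maximization.}
The threshold for submodular set functions is $\frac12$~\cite{FMV11,BFNS15}. Thresholds for $k$-submodular functions are studied in~\cite{WZ16,ITY16} and, very recently, in~\cite{Chen26}.

\paragraph{Online Learning.}
Choosing a sampling distribution together with an estimator by duality is familiar from exploration by optimization~\cite{LS20}. That work bounds regret under partial feedback. It does not give a gap between polynomial and exponential dependence on $n$.

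\subsection{Overview and Organization}

Section~\ref{sec:prelim} defines the problem. Section~\ref{sec:center} introduces halfspaces, centerpoints and blind spots. We give the algorithms in Section~\ref{sec:alg} and the lower bound in Section~\ref{sec:lower}, and combine them in Section~\ref{sec:dichotomy}. Appendix~\ref{app:nondeg} verifies nondegeneracy for the named classes, and Appendix~\ref{app:lp} shows how to compute centerpoints.

\section{Preliminaries}\label{sec:prelim}

Fix a set $D$ of $q\ge2$ elements and a probability distribution $\omega$ on operations $g:D^2\to D$. A multimorphism corresponds to choosing $\sqcap$ or $\sqcup$ by a fair coin. We call $\omega$ rational if its probabilities are.

\begin{definition}[$\omega$-Submodular Function]
The \emph{defect} of $f:D^n\to\R$ at a pair $x,x'\in D^n$ is
\[
  \Delta f(x,x'):=\tfrac12 f(x)+\tfrac12 f(x')-\E_{g\sim\omega}\, f(g(x,x')).
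\]
We call $f$ \emph{$\omega$-submodular} if $\Delta f\ge0$ everywhere, and write $\F_n$ for the set of these functions.
\end{definition}

The set $\F_n$ is a polyhedral cone containing the constants. If $f\in\F_k$ and $j_1,\dots,j_k\in[n]$, then $x\mapsto f(x_{j_1},\dots,x_{j_k})$ lies in $\F_n$.

\begin{definition}[Nondegeneracy]
A pair $(x,x')$ is \emph{neutral} if $g(x,x')$ has the same distribution as a fair choice between $x$ and $x'$. We call $\omega$ \emph{nondegenerate} if some $h\in\F_2$ has positive defect at all non-neutral pairs of points of $D^2$.
\end{definition}

All functions have defect zero at neutral pairs. Given a pair $(x,x')$, call a coordinate $j$ \emph{broken} if the one-dimensional pair $(x_j,x'_j)$ is not neutral. Otherwise, call it \emph{fixed} if $x_j=x'_j$ and \emph{swapping} if $x_j\ne x'_j$. The \emph{signature} of a swapping coordinate is the set of $g$ in the support of $\omega$ with $g(x_j,x'_j)=x_j$. It has probability $\frac12$, and the other operations in the support return $x'_j$.

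Two coordinates, possibly equal, \emph{clash} if one is broken, or if both are swapping with different signatures. Let $\kappa(x,x')$ be the fraction of the $n^2$ ordered pairs of coordinates that clash.

\begin{lemma}\label{lem:psi}
Let $\omega$ be nondegenerate. There are an integer $B$ and functions $\Psi_n:D^n\to\{0,\dots,Bn^2\}$ with $\Delta\Psi_n\ge n^2\kappa$. If $H:D^n\to\R$ takes values in an interval of length $w$, then $H+w\Psi_n\in\F_n$.
\end{lemma}
\begin{proof}
Scale $h$ so that its defect at non-neutral pairs is at least $2$, round it down, and add a constant. This gives $h:D^2\to\{0,\dots,B\}$ with defect at least $1$ at these pairs. Set $\Psi_n(x):=\sum_{i,j\in[n]}h(x_i,x_j)$.

If $i$ and $j$ clash, then the pair $((x_i,x_j),(x'_i,x'_j))$ is not neutral. This is clear if a coordinate is broken. If the signatures differ, some $g$ returns $(x_i,x'_j)$ or $(x'_i,x_j)$, and neither is one of the two inputs. Hence $\Delta\Psi_n\ge n^2\kappa$.

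If no coordinates clash, then none is broken and all swapping coordinates share a signature, so $(x,x')$ is neutral. Thus $\Delta\Psi_n\ge1$ at every non-neutral pair, while $|\Delta H|\le w$.
\end{proof}

So $\F_n$ spans $\R^{D^n}$ if $\omega$ is nondegenerate. Conversely, if $\F_2$ spans $\R^{D^2}$, then each non-neutral pair has positive defect for some member of $\F_2$, and we can sum these members. This justifies the description in the introduction. \emph{From now on, $\omega$ is nondegenerate.}

We treat minimization and maximization together. Fix a sign $\sg\in\{+1,-1\}$ and a ratio $\alpha>0$, and let
\[
  \K_n:=\{f:D^n\to\R \mid \sg f\in\F_n\text{ and }\sg f\ge0\}.
\]

\begin{definition}[Approximate Solution]
An \emph{$(\alpha,\eps)$-solution} of $f\in\K_n$ is a point $x$ with $f(x)\le\alpha\min f+\eps\|f\|_\infty$.
\end{definition}

For $\sg=+1$ and $\alpha=1$, this is minimization with additive error. For $\sg=-1$, it is an $(\alpha-\eps)$-approximate maximizer of the nonnegative $\omega$-submodular function $-f$. Algorithms know $\omega$, $n$ and $\eps\in(0,1]$, access $f$ by value queries, and must succeed with probability at least $\frac23$. Asymptotic notation hides dependence on $\omega$ and $\alpha$, and $\widetilde O$ also hides powers of $\log\frac n\eps$.

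We will use two classical results.

\begin{theorem}[Gr\"unbaum~\cite{Gru60}]\label{thm:grunbaum}
A closed halfspace containing the centroid of a convex body contains at least a $\frac1e$-fraction of its volume.
\end{theorem}

\begin{theorem}[Hoeffding~\cite{Hoe63}]\label{thm:hoeffding}
Let $m$ random values from an interval of length $w$ be independent, or drawn uniformly without replacement from a finite population. Their average differs from its expectation by more than $t$ with probability at most $2e^{-2mt^2/w^2}$.
\end{theorem}

\section{Halfspaces and Centerpoints}\label{sec:center}

Let $\Pi_n$ be the set of tuples $z=(z_1,\dots,z_n)$ of probability distributions on $D$. It is a polytope of dimension $d:=n(q-1)$, and we identify its vertices with $D^n$. A \emph{marginal vector} is a point $\mu\in\Pi_n$ whose entries are positive and rational. For $\lambda,f\in\R^{D^n}$, we write $\ip\lambda f:=\sum_x\lambda(x)f(x)$.

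\subsection{Halfspaces}

We first describe how values of $f$ can rule out candidates.

\begin{definition}[Probe and Halfspace]
An \emph{$\alpha$-probe} $(\nu,\ell)$ consists of a probability distribution $\nu$ on $D^n$ and vectors $\ell_{i,a}\in\R^{D^n}$, for $i\in[n]$ and $a\in D$, such that
\begin{equation}\label{eq:probe}
  \ip\nu f+\sum_{i=1}^n\ip{\ell_{i,y_i}}f\le\alpha f(y)\qquad\text{for all }f\in\K_n\text{ and }y\in D^n.
\end{equation}
For $f\in\K_n$, set $\ell^f(z):=\sum_{i,a}z_i(a)\ip{\ell_{i,a}}f$. The \emph{halfspace} of $f$ is $\{z\in\Pi_n\mid\ell^f(z)\ge0\}$.
\end{definition}

If the halfspace contains a minimizer of $f$, then $\ip\nu f\le\alpha\min f$, and sampling from $\nu$ solves the problem. Otherwise, we can discard the halfspace. To make progress in both cases, we need to control its position before seeing $f$.

\begin{definition}[Centerpoint]
An $\alpha$-probe is an \emph{$\alpha$-centerpoint} for a marginal vector $\mu$ if
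\begin{equation}\label{eq:center}
  \sum_{a\in D}\mu_i(a)\,\ell_{i,a}=0\qquad\text{for all }i\in[n].
\end{equation}
\end{definition}

A centerpoint satisfies $\ell^f(\mu)=0$ for every $f$.

\subsection{Properties of Centerpoints}

The definition does not bound the vectors $\ell_{i,a}$, but nondegeneracy does. Let $A:=1+\alpha$.

\begin{lemma}\label{lem:norm}
Let $(\nu,\ell)$ be an $\alpha$-centerpoint for $\mu\in\Pi_n$. Then
\begin{enumerate}
\item[(a)] $\ell^f(z)\le A\|f\|_\infty$ for all $f\in\K_n$ and $z\in\Pi_n$, and
\item[(b)] $\|\ell_{i,a}\|_1\le A(2Bn^2+2)/\mu_i(a)$ for all $i$ and $a$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) holds at the vertices by~\eqref{eq:probe}, and hence everywhere.

For (b), let $f\in\K_n$, and obtain $z$ from $\mu$ by replacing $\mu_i$ with the point mass at $a$. By~\eqref{eq:center} and (a), we have $\ip{\ell_{i,a}}f=\ell^f(z)\le A\|f\|_\infty$. This holds for all $a$, so~\eqref{eq:center} also gives $\mu_i(a)\ip{\ell_{i,a}}f\ge-A\|f\|_\infty$. Together,
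\[
  |\ip{\ell_{i,a}}f|\le A\|f\|_\infty/\mu_i(a).
\]
Let $H(x)$ be the sign of $\ell_{i,a}(x)$. By Lemma~\ref{lem:psi}, both functions $f_\pm:=\sg(2\Psi_n+1\pm H)$ lie in $\K_n$, and $\|f_\pm\|_\infty\le2Bn^2+2$. The claim follows from $\|\ell_{i,a}\|_1=\frac12|\ip{\ell_{i,a}}{f_+-f_-}|$.
\end{proof}

\subsection{Existence of Centerpoints}

We now identify the only obstruction to a centerpoint.

\begin{definition}[Blind Spot]
An \emph{$\alpha$-blind spot} for a marginal vector $\mu\in\Pi_n$ is a family $(f_y)_{y\in D^n}$ of functions in $\K_n$ whose sum $\bar f:=\sum_yf_y$ satisfies
\begin{align}
  \sum_{y:\,y_i=a}f_y&=\mu_i(a)\,\bar f\qquad\text{for all }i\in[n]\text{ and }a\in D,\label{eq:blind}\\
  \alpha\sum_yf_y(y)&<\min\bar f.\label{eq:gap}
\end{align}
\end{definition}

One may think of $f_y$ as a function with planted solution $y$, weighted by the probability of $y$.

\begin{theorem}[Centerpoint Alternative]\label{thm:alt}
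Every marginal vector has either an $\alpha$-centerpoint or an $\alpha$-blind spot, but not both.
\end{theorem}
\begin{proof}
Suppose that both exist. Apply~\eqref{eq:probe} to $f_y$ and $y$, and sum over $y$. By~\eqref{eq:blind} and~\eqref{eq:center}, the terms involving $\ell$ cancel. We get $\ip\nu{\bar f}\le\alpha\sum_yf_y(y)$, contradicting~\eqref{eq:gap}.

Now suppose that there is no centerpoint. Let $\delta_y$ be the point mass at $y$, and let $\K_n^*$ be the dual cone of $\K_n$. Consider the tuples
\[
  \Big(\alpha\delta_y-\nu-\sum_i\ell_{i,y_i}\Big)_{y\in D^n},
\]
where $\nu$ is any distribution and $\ell$ satisfies~\eqref{eq:center}. They form a polyhedron, which by assumption is disjoint from the polyhedral cone $(\K_n^*)^{D^n}$. Disjoint nonempty polyhedra can be strictly separated. So there is a tuple $(f_y)_y$ that is nonnegative on the cone and negative on the polyhedron. The first property says that $f_y\in\K_n^{**}=\K_n$. The second says that
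\begin{equation}\label{eq:sep}
  \alpha\sum_yf_y(y)<\ip\nu{\bar f}+\sum_{i,a}\Big\langle\ell_{i,a},\sum_{y:\,y_i=a}f_y\Big\rangle
\end{equation}
for all admissible $\nu$ and $\ell$. Taking $\ell=0$ and a point mass $\nu$ gives~\eqref{eq:gap}.

The admissible $\ell$ form a linear space, so the last sum in~\eqref{eq:sep} vanishes on all of them. Take $\ell_{i,a}=\lambda/\mu_i(a)$ and $\ell_{i,b}=-\lambda/\mu_i(b)$ for $a\neq b$ and arbitrary $\lambda$, with all other vectors zero. It follows that $\sum_{y:y_i=a}f_y/\mu_i(a)$ does not depend on $a$. Averaging over $a\sim\mu_i$ shows that it equals $\bar f$, which is~\eqref{eq:blind}.
\end{proof}

\subsection{Two Classical Examples}

Both objects are familiar for submodular set functions, where $D=\{0,1\}$.

\begin{example}[Minimization]
Order the coordinates so that the numbers $m_i:=\mu_i(1)$ are nonincreasing, and let $m_0:=1$, $m_{n+1}:=0$ and $S_j:=\{1,\dots,j\}$. Set $\nu(S_j):=m_j-m_{j+1}$ and $\ip{\ell_{i,a}}f:=(a-m_i)(f(S_i)-f(S_{i-1}))$. For $\alpha=1$, condition~\eqref{eq:probe} is the greedy inequality $f(\emptyset)+\sum_{i\in y}(f(S_i)-f(S_{i-1}))\le f(y)$. So $1$-centerpoints always exist.
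\end{example}

\begin{example}[Maximization]
Let $\mu$ be uniform, and let $-f_y(x)$ be $2^{-n}$ times the number of pairs $i<j$ with $y_i\ne y_j$ and $x_i\ne x_j$. Complementing $y$ does not change $f_y$, so~\eqref{eq:blind} holds. Moreover, $\sum_yf_y(y)=-n(n-1)/4$ and $\min\bar f\ge-n^2/8$. This is an $\alpha$-blind spot whenever $\alpha>\frac{n}{2(n-1)}$, in line with the bound $\frac12$ of~\cite{FMV11}.
\end{example}

\section{Optimizing with Centerpoints}\label{sec:alg}

In this section, we assume that every marginal vector, for every $n$, has an $\alpha$-centerpoint.

\subsection{Finding Solutions with Few Queries}

We keep a convex search space $S\subseteq\Pi_n$ and cut it through its centroid. Lemma~\ref{lem:norm} is useful only away from the boundary of $\Pi_n$, so we first round the centroid. Let $Q:=\lceil24qA/\eps\rceil$ and $\gamma:=q/Q\le\eps/(24A)$. A \emph{grid vector} is a point of $\Pi_n$ whose entries are positive multiples of $1/Q$.

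\begin{lemma}\label{lem:round}
For every $p\in\Pi_n$, there are a grid vector $\mu$ and $p'\in\Pi_n$ with $\mu=(1-\gamma)p+\gamma p'$.
\end{lemma}
\begin{proof}
For each $i$, the integers $\lfloor(Q-q)p_i(a)\rfloor+1$ sum to at most $Q$. Increase one of them until the sum is $Q$, and divide by $Q$. The result $\mu$ is entrywise at least $(1-\gamma)p$.
\end{proof}

Let $y^\star$ be a minimizer of $f$, and let $Z:=(1-\gamma)y^\star+\gamma\Pi_n$. The next lemma protects $Z$ until we have found a good distribution.

\begin{lemma}\label{lem:survive}
Let $f\in\K_n$ with $\|f\|_\infty=1$, let $p$ and $\mu$ be as in Lemma~\ref{lem:round}, and let $(\nu,\ell)$ be an $\alpha$-centerpoint for $\mu$. If $\ip\nu f\ge\alpha\min f+\frac\eps2$, then $\ell^f(z)\le\ell^f(p)-\frac\eps8$ for all $z\in Z$.
\end{lemma}
\begin{proof}
We have $0=\ell^f(\mu)=(1-\gamma)\ell^f(p)+\gamma\ell^f(p')$. With Lemma~\ref{lem:norm}(a) and $\gamma\le\frac12$, this gives $\ell^f(p)\ge-2\gamma A$. By~\eqref{eq:probe}, we have $\ell^f(y^\star)\le-\frac\eps2$. Hence every $z\in Z$ satisfies $\ell^f(z)\le-\frac\eps4+\gamma A$. It remains to note that $3\gamma A\le\frac\eps8$.
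\end{proof}

\begin{theorem}\label{thm:queries}
If all marginal vectors have $\alpha$-centerpoints, then an $(\alpha,\eps)$-solution of $f\in\K_n$ can be found with $\widetilde O(n^8/\eps^4)$ queries.
\end{theorem}
\begin{proof}
Start with $S=\Pi_n$ and perform $T:=\lceil3d\ln\frac1\gamma\rceil$ rounds of the following form, for a number $m$ chosen below.
\begin{enumerate}
\item Round the centroid $p$ of $S$ to a grid vector $\mu$, and take a centerpoint $(\nu,\ell)$ for $\mu$.
\item Query $m$ independent samples from $\nu$.
\item For each nonzero $\ell_{i,a}$, draw $m$ independent points $x$ with probabilities $|\ell_{i,a}(x)|/\|\ell_{i,a}\|_1$. Estimate $\ip{\ell_{i,a}}f$ by the average of $\|\ell_{i,a}\|_1\operatorname{sign}(\ell_{i,a}(x))f(x)$. Let $\hat\ell$ be the resulting estimate of $\ell^f$.
\item If $\hat\ell$ is constant on $\Pi_n$, stop. Otherwise, replace $S$ by $\{z\in S\mid\hat\ell(z)\le\hat\ell(p)\}$.
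\end{enumerate}
Return the best point queried.

Scaling $f$ by a positive number does not affect the algorithm, and $f=0$ is trivial, so assume $\|f\|_\infty=1$. The estimates are unbiased. By Lemma~\ref{lem:norm}(b), the averaged terms have absolute value at most $A(2Bn^2+2)Q=O(n^2/\eps)$. By Theorem~\ref{thm:hoeffding} and a union bound, some $m=\widetilde O(n^6/\eps^4)$ ensures the following with probability at least $\frac23$. In all rounds, every estimate in step 3 has error at most $\frac\eps{20n}$, and the average value in step 2 is within $\frac\eps2$ of $\ip\nu f$. Assume that this happens.

If some round has $\ip\nu f<\alpha\min f+\frac\eps2$, then its step 2 queries an $(\alpha,\eps)$-solution. Suppose that no round does. Since $|\hat\ell-\ell^f|\le\frac\eps{20}$ on $\Pi_n$, Lemma~\ref{lem:survive} gives $\hat\ell(z)<\hat\ell(p)$ for all $z\in Z$ in each round. Thus we never stop early, and $Z\subseteq S$ throughout. But Theorem~\ref{thm:grunbaum} shows that in the end
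\[
  \vol S\le(1-\tfrac1e)^T\vol\Pi_n<\gamma^d\vol\Pi_n=\vol Z,
\]
a contradiction. The number of queries is at most $T(nq+1)m$.
\end{proof}

\subsection{Polynomial Time for Fixed Accuracy}

The grid does not depend on $n$. For fixed $\eps$, a grid vector therefore has only a constant number of different components $\mu_i$, and we can exploit its symmetry. The following lemma is proved in Appendix~\ref{app:lp}.

\begin{lemma}\label{lem:lp}
Let $\omega$ and $\alpha$ be rational, and let $Q$ be fixed. If a grid vector has an $\alpha$-centerpoint, then one can compute in time $\poly(n)$ a description of such a centerpoint with which the sampling and weighting in steps 2 and 3 take polynomial time.
\end{lemma}

\begin{theorem}\label{thm:time}
If $\omega$ and $\alpha$ are rational and all marginal vectors have $\alpha$-centerpoints, then for each fixed $\eps$, an $(\alpha,\eps)$-solution of a rational-valued $f\in\K_n$ can be found in randomized polynomial time.
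\end{theorem}
\begin{proof}
Only the centroids remain to be replaced. View $\Pi_n$ as a full-dimensional subset of $[0,1]^d$ by dropping one entry of each distribution. The central-cut ellipsoid method~\cite[Theorem~3.2.1]{GLS88} proposes rational points $p$ and receives a nonzero rational vector $c$ for each. After time polynomial in $d$, $\log\frac1v$ and the encoding lengths of these vectors, every convex subset of $[0,1]^d$ that satisfies all cuts $\ip cz\le\ip cp$ has volume at most $v$.

Take $v:=\frac12\vol Z=\frac12\gamma^d((q-1)!)^{-n}$. If $p\notin\Pi_n$, answer with a violated facet of $\Pi_n$. Otherwise, perform a round as above for this $p$, using Lemma~\ref{lem:lp}, and answer with the gradient of $\hat\ell$. We adjust $m$ to the new, still polynomial, number of rounds. As before, $Z$ satisfies all cuts unless a solution is queried.
\end{proof}

\section{Lower Bounds from Blind Spots}\label{sec:lower}

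We now show that one blind spot, of any size, hides a solution in all large dimensions.

\begin{theorem}\label{thm:hide}
Suppose that some marginal vector has an $\alpha$-blind spot. Then there are constants $\Gamma,L,\eta>0$ such that for all large $n$, there are $f^0\in\K_n$ and a random $f^\star\in\K_n$, both bounded by $L$ in absolute value, with
\begin{enumerate}
\item[(a)] $\alpha\min f^\star\le\min f^0-\Gamma$ always, and
\item[(b)] $\Pr[f^\star(x)\ne f^0(x)]\le2^{-\eta n}$ for every $x\in D^n$.
\end{enumerate}
\end{theorem}

\subsection{Blowing Up a Blind Spot}

Fix an $\alpha$-blind spot $(f_y)_{y\in D^k}$ for $\mu\in\Pi_k$. Let $N$ be such that all $\mu_i(a)N$ are integers, and let $n=kN$. Other values of $n$ are handled by adding a bounded number of coordinates that the functions ignore. In this section, $C$ denotes constants that depend only on $\omega$ and the blind spot, and may change between occurrences. Vector norms are Euclidean.

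Split the coordinates into $k$ groups of size $N$. Choose $x^\star\in D^n$ uniformly among the points that take each value $a$ exactly $\mu_i(a)N$ times in each group $i$. Let $I_{i,a}$ be the set of coordinates in group $i$ where $x^\star$ equals $a$.

The \emph{profile} $\pi(x)$ of $x\in D^n$ lists, for all $i$ and $a$, the empirical distribution $\pi_{i,a}(x)$ of the entries of $x$ in $I_{i,a}$. Profiles lie in the compact convex set $\X\subset\R^{[k]\times D\times D}$ of all tuples of $kq$ distributions on $D$. Note that $\pi(x)$ is a sum of $n$ vectors of norm at most $C/n$, where the $j$-th vector is a function of $x_j$. For $\pi\in\R^{[k]\times D\times D}$, define
\[
  \bar\pi_i:=\sum_a\mu_i(a)\pi_{i,a},\qquad \xi_{i,a}:=\pi_{i,a}-\bar\pi_i,\qquad \rho:=\|\xi\|.
\]
For the profile of $x$, the vector $\bar\pi_i$ is the empirical distribution of $x$ in group $i$, so it does not depend on $x^\star$. The number $\rho$ measures how strongly $x$ is correlated with $x^\star$.

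Let $F_y(z_1,\dots,z_k):=\sum_{u\in D^k}f_y(u)\prod_iz_i(u_i)$ be the multilinear extension of $f_y$, and let $\bar F:=\sum_yF_y$. Set
\[
  G(\pi):=\sum_{y\in D^k}F_y(\pi_{1,y_1},\dots,\pi_{k,y_k}),\qquad G_0(\pi):=\bar F(\bar\pi_1,\dots,\bar\pi_k),\qquad J:=G-G_0 .
\]

\begin{lemma}\label{lem:J}
The functions $x\mapsto G(\pi(x))$ and $x\mapsto G_0(\pi(x))$ lie in $\K_n$. On $\X$, we have
\[
  |J|\le C\rho^2,\qquad\|\nabla J\|\le C\rho,\qquad\|\nabla^2J\|\le C.
\]
\end{lemma}
\begin{proof}
Both functions are nonnegative combinations of functions $x\mapsto f_y(x_{j_1},\dots,x_{j_k})$, which proves the first claim.

Substitute $\pi_{i,a}=\bar\pi_i+\xi_{i,a}$ in $G$ and expand by multilinearity. The terms without $\xi$ add up to $G_0$. By~\eqref{eq:blind}, the terms with $\xi$ in position $i$ only add up to
\[
  \bar F\Big(\bar\pi_1,\dots,\sum_a\mu_i(a)\xi_{i,a},\dots,\bar\pi_k\Big)=0,
\]
because $\sum_a\mu_i(a)\xi_{i,a}=0$. So $J$ is a fixed polynomial in $\bar\pi$ and $\xi$ whose monomials all contain at least two entries of $\xi$. The bounds follow, as $\X$ is compact.
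\end{proof}

\subsection{Flattening}

An exact oracle still reveals $J$. We therefore switch from $G$ to $G_0$ for small $\rho$, and we do so slowly on a logarithmic scale.

Let $\rho_\star:=\rho(\pi(x^\star))$. At this profile, $\xi_{i,a}=\delta_a-\mu_i$, so $\rho_\star$ is a positive constant. Fix a smooth function $\zeta:\R\to[0,1]$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. For a parameter $\theta\in(0,1]$, on which the constants $C$ do not depend, let
\[
  \chi(r):=\zeta\big(1+\theta\ln(r/\rho_\star)\big),\qquad\chi(0):=0,\qquad\phi:=\chi(\rho),\qquad\widehat G:=G_0+\phi J .
\]
Then $\phi=1$ where $\rho\ge\rho_\star$, and $\phi=0$ where $\rho\le\rho_0:=\rho_\star e^{-1/\theta}$. In particular, $\phi$ is smooth. Since $\rho$ is the norm of a linear map, we have $\|\nabla\rho\|\le C$ and $\|\nabla^2\rho\|\le C/\rho$ where $\rho>0$. The chain rule gives
\begin{equation}\label{eq:phi}
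  \|\nabla\phi\|\le C\theta/\rho,\qquad\|\nabla^2\phi\|\le C\theta/\rho^2 .
\end{equation}

Our first lemma says that on any convex set, $\widehat G$ is close to a fixed mixture of $G_0$ and $G$.

\begin{lemma}\label{lem:local}
Let $X\subseteq\X$ be nonempty, compact and convex, with diameter $t$. There is $c\in[0,1]$ such that $R:=\widehat G-(1-c)G_0-cG$ satisfies
\[
  \|\nabla R(u)\|\le C\theta\qquad\text{and}\qquad\|\nabla R(u)-\nabla R(v)\|\le C\theta t\qquad\text{for all }u,v\in X.
\]
\end{lemma}
\begin{proof}
Let $r:=\max_X\rho$ and $c:=\chi(r)$, so that $R=(\phi-c)J$. Where $\rho=0$, Lemma~\ref{lem:J} gives $\nabla R=0$. At the other points of $X$, we have $|\phi-c|\le C\theta\ln(r/\rho)$. The product rule, Lemma~\ref{lem:J} and~\eqref{eq:phi} then give
\[
  \|\nabla R\|\le C\theta\rho\Big(1+\ln\frac r\rho\Big)\le C\theta r,\qquad\|\nabla^2R\|\le C\theta\Big(1+\ln\frac r\rho\Big).
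\]
Since $r\le C$, the first claim follows.

If $\rho>r/2$ on all of $X$, then $\|\nabla^2R\|\le C\theta$ on $X$, and the second claim follows by convexity. Otherwise, $\rho$ varies by at least $r/2$ on $X$. Then $r\le Ct$, so $\|\nabla R\|\le C\theta t$ on $X$, which also implies the second claim.
\end{proof}

We can now bound the damage done by the cutoff. The important point is that the bound is proportional to $\kappa$, which is the slack that $\Psi_n$ provides.

\begin{lemma}\label{lem:defect}
There is a constant $C_0>0$, independent of $\theta$, $N$ and $x^\star$, such that $\hat f(x):=\widehat G(\pi(x))$ satisfies $\sg\Delta\hat f(x,x')\ge-C_0\theta\,\kappa(x,x')$ for all $x,x'\in D^n$.
\end{lemma}
\begin{proof}
Let $\beta$ be the fraction of broken coordinates of $(x,x')$. Let $s_\sigma$ be the fraction of swapping coordinates with signature $\sigma$, and let $s:=\sum_\sigma s_\sigma$. Choose a most frequent signature $\sigma^\ast$ and set $s':=s-s_{\sigma^\ast}$. If no coordinate is swapping, set $s':=0$. Counting clashes gives
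\begin{equation}\label{eq:kappa}
  \kappa(x,x')\ge\beta+\sum_\sigma s_\sigma(s-s_\sigma)\ge\beta+ss'.
\end{equation}
Let $X$ be the convex hull of the profiles of all points that agree with $x$ on the fixed coordinates. Its diameter is at most $C(\beta+s)$. Take $c$ and $R$ from Lemma~\ref{lem:local}. By Lemma~\ref{lem:J}, the mixture $(1-c)G_0+cG$ defines a function in $\K_n$. It therefore suffices to show that $|\Delta(R\circ\pi)(x,x')|\le C\theta\kappa(x,x')$.

Let $x^\circ$ agree with $x'$ on the swapping coordinates of signature $\sigma^\ast$, and with $x$ elsewhere. Define two random pairs of points.
\begin{itemize}
\item $(U,U^\circ)$ is $(x,x)$ or $(x',x^\circ)$, by a fair coin.
\item $V:=g(x,x')$ for $g\sim\omega$. We set $V^\circ:=x$ if $g\in\sigma^\ast$, and $V^\circ:=x^\circ$ otherwise.
\end{itemize}
If no coordinate is swapping, then $x^\circ=x$ and we simply set $V^\circ:=x$. All four points have their profiles in $X$. The points $U^\circ$ and $V^\circ$ have the same distribution, so
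\[
  \Delta(R\circ\pi)(x,x')=\E\big[R(\pi(U))-R(\pi(U^\circ))\big]-\E\big[R(\pi(V))-R(\pi(V^\circ))\big].
\]
Moreover, $U$ and $U^\circ$ can differ only on broken coordinates and on swapping coordinates whose signature is not $\sigma^\ast$. The same holds for $V$ and $V^\circ$. In both cases, the two profiles are thus within distance $C(\beta+s')$.

Let $\Lambda:=\nabla R(\pi(x))$. By Lemma~\ref{lem:local}, we have $|R(u)-R(v)-\ip\Lambda{u-v}|\le C\theta(\beta+s)\|u-v\|$ for $u,v\in X$. Applying this to both expectations and using $\E\pi(U^\circ)=\E\pi(V^\circ)$, we obtain
\[
  |\Delta(R\circ\pi)(x,x')|\le\big|\ip\Lambda{\E\pi(U)-\E\pi(V)}\big|+C\theta(\beta+s)(\beta+s').
\]
On each coordinate that is not broken, $U$ and $V$ have the same distribution. Hence $\|\E\pi(U)-\E\pi(V)\|\le C\beta$, and the first term is at most $C\theta\beta$. Finally, $(\beta+s)(\beta+s')\le2\beta+ss'$, and~\eqref{eq:kappa} completes the proof.
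\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hide}]
Define
\[
  f^\star(x):=\widehat G(\pi(x))+\sg\frac{C_0\theta}{n^2}\Psi_n(x),\qquad f^0(x):=G_0(\pi(x))+\sg\frac{C_0\theta}{n^2}\Psi_n(x).
\]
The function $f^0$ does not depend on $x^\star$, and it lies in $\K_n$. By Lemmas~\ref{lem:psi} and~\ref{lem:defect}, we have $\sg f^\star\in\F_n$. Since $\widehat G$ is pointwise a convex combination of $G_0$ and $G$, we also have $\sg f^\star\ge0$. Thus $f^\star\in\K_n$. With $\tau:=C_0B\theta$, both functions are bounded by $L:=\sum_y\|f_y\|_\infty+\tau$.

Let $\Gamma:=\frac12\big(\min\bar f-\alpha\sum_yf_y(y)\big)$, which is positive by~\eqref{eq:gap}. Fix $\theta$ so small that $(1+\alpha)\tau\le\Gamma$. The values of $G_0$ on $\X$ are averages of values of $\bar f$, so $\min f^0\ge\min\bar f-\tau$. At the profile of $x^\star$, we have $\phi=1$ and $G=\sum_yf_y(y)$. Therefore
\[
  \alpha\min f^\star\le\alpha\sum_yf_y(y)+\alpha\tau=\min\bar f-2\Gamma+\alpha\tau\le\min f^0-\Gamma,
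\]
which is (a).

For (b), fix $x$. If $f^\star(x)\ne f^0(x)$, then $\rho(\pi(x))>\rho_0$. So one of the $kq^2$ entries of $\xi$ exceeds $\rho_0/(q\sqrt k)$ in absolute value. Each $I_{i,a}$ is a uniformly random subset of group $i$ of size $\mu_i(a)N$. Each entry of $\xi$ is thus the deviation of a sample average, drawn without replacement, from its expectation. Since $\rho_0$ is a constant, Theorem~\ref{thm:hoeffding} bounds the probability by $2^{-\Omega(n)}$.
\end{proof}

\section{The Dichotomy}\label{sec:dichotomy}

\subsection{Minimization and Maximization}

\begin{theorem}[Dichotomy]\label{thm:dichotomy}
Let $\omega$ be nondegenerate, let $\sg\in\{+1,-1\}$, and let $\alpha>0$. Exactly one of the following holds.
\begin{enumerate}
\item Every marginal vector has an $\alpha$-centerpoint, and $(\alpha,\eps)$-solutions can be found with $\widetilde O(n^8/\eps^4)$ queries. If $\omega$ and $\alpha$ are rational, they can be found in randomized polynomial time for each fixed $\eps$.
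\item Some marginal vector has an $\alpha$-blind spot, and for some $\eps>0$, every randomized algorithm needs $2^{\Omega(n)}$ queries to find $(\alpha,\eps)$-solutions.
\end{enumerate}
\end{theorem}
\begin{proof}
By Theorems~\ref{thm:alt}, \ref{thm:queries} and~\ref{thm:time}, it remains to prove the lower bound. Take $f^0$ and $f^\star$ from Theorem~\ref{thm:hide}, and let $\eps:=\min\{1,\Gamma/(2L)\}$. By (a), every $(\alpha,\eps)$-solution $x$ of $f^\star$ has $f^\star(x)<\min f^0$.

Consider an algorithm with at most $T$ queries, and fix its random choices. On $f^0$, it queries or outputs at most $T+1$ points. By (b), $f^\star$ agrees with $f^0$ on all of them except with probability $(T+1)2^{-\eta n}$. If it does, the algorithm behaves in the same way on $f^\star$ and fails. Success probability $\frac23$ thus requires $T+1\ge\frac23\cdot2^{\eta n}$.
\end{proof}

\begin{corollary}[Exact Minimization]\label{cor:min}
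Let $\omega$ be nondegenerate. Either every $\omega$-submodular $f:D^n\to\{0,\dots,M\}$ can be minimized exactly with $\poly(n,M)$ queries, or this needs $2^{\Omega(n)}$ queries already for $M=O(n^2)$. The former holds if and only if all marginal vectors have $1$-centerpoints for $\sg=+1$.
\end{corollary}
\begin{proof}
If the centerpoints exist, apply Theorem~\ref{thm:queries} with $\eps=\frac1{2M}$. Otherwise, take $f^0$ and $f^\star$ from Theorem~\ref{thm:hide}, and let $W:=\lceil(Bn^2+2)/\Gamma\rceil$. By Lemma~\ref{lem:psi}, the functions $\lfloor Wf^0\rfloor+\Psi_n$ and $\lfloor Wf^\star\rfloor+\Psi_n$ are $\omega$-submodular. Their values are nonnegative integers of size $O(n^2)$, and they agree wherever $f^0$ and $f^\star$ do. The minimum of the first exceeds $W\min f^0-1$, while that of the second is at most $W\min f^0-2$. The argument of Theorem~\ref{thm:dichotomy} now applies.
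\end{proof}

For maximization, define
\[
  \alpha_\omega:=\inf\frac{\max\bar f}{\sum_yf_y(y)}.
\]
The infimum is over all $n$ and all families $(f_y)_{y\in D^n}$ of nonnegative $\omega$-submodular functions that satisfy~\eqref{eq:blind} for some marginal vector and have a positive denominator. Constant functions show that $\alpha_\omega\le1$.

\begin{corollary}[Maximization Threshold]\label{cor:max}
Let $\omega$ be nondegenerate and rational. For every fixed $\alpha<\alpha_\omega$, nonnegative $\omega$-submodular functions can be maximized within ratio $\alpha$ in randomized polynomial time. Every ratio $\alpha>\alpha_\omega$ needs $2^{\Omega(n)}$ queries.
\end{corollary}
\begin{proof}
For $\sg=-1$, an $\alpha$-blind spot exists if and only if $\alpha>\alpha_\omega$. This gives the lower bound. For $0<\alpha<\alpha_\omega$, apply Theorem~\ref{thm:dichotomy} with a rational $\alpha'\in(\alpha,\alpha_\omega)$ and $\eps=\alpha'-\alpha$.
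\end{proof}

\subsection{Comparison with Explicit Sums}

We close by showing that our dividing line is not that of~\cite{TZ16}. Let $D$ be the vertex set of a rooted tree. Let $a\sqcap b$ be the nearest common ancestor of $a$ and $b$, and let $a\sqcup b$ be the vertex on the path between them at distance $\dist(a,a\sqcap b)$ from $b$. Both operations are commutative. They define Kolmogorov's \emph{weakly tree-submodular} functions~\cite{Kol11}, whose explicit sums can be minimized in polynomial time for every tree~\cite{KTZ15}.

\begin{example}
Let the root $o$ have children $u$ and $v$, and let $u$ have children $u_1$ and $u_2$. We claim that this binary tree falls on the exponential side of Corollary~\ref{cor:min}. The construction is in the style of~\cite{SF11}.

Draw $y_1,\dots,y_n$ independently, equal to $v,u_1,u_2$ with probabilities $\frac35,\frac15,\frac15$. Let
\[
  P(x):=\sum_i\dist(o,x_i),\qquad P'(x):=\sum_i\dist(y_i,x_i)-1,\qquad f:=\min\{P,P'\}.
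\]
The vertices $a\sqcap b$ and $a\sqcup b$ lie symmetrically on the path from $a$ to $b$, and distances in a tree are convex along paths. So $P$ and $P'$ are weakly tree-submodular. Passing from $a$ to $a\sqcap b$ reduces the distance to $o$ by exactly $\dist(b,a\sqcup b)$. With the triangle inequality, this gives $P(x)+P'(x')\ge P(x\sqcap x')+P'(x\sqcup x')$. By commutativity, these inequalities cover all cases, and $f$ is weakly tree-submodular.

For $a=o,u,v,u_1,u_2$, the expectation of $\dist(y_i,a)-\dist(o,a)$ is $\frac75,\frac35,\frac15,\frac15,\frac15$, respectively. By Theorem~\ref{thm:hoeffding}, each fixed $x$ has $f(x)=P(x)\ge0$ except with probability $2^{-\Omega(n)}$. Since $f(y)=-1$, the argument of Theorem~\ref{thm:dichotomy} shows that minimizing $f$ needs $2^{\Omega(n)}$ queries. The values of $f+1$ are integers in $[0,2n+1]$, which proves the claim.
\end{example}

\appendix

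\section{More on Nondegeneracy}\label{app:nondeg}

For multimorphisms, nondegeneracy follows from a condition on single coordinates.

\begin{lemma}
Let $\omega$ choose $\sqcap$ or $\sqcup$ by a fair coin. Suppose that there are $e,r:D\to\R$ such that $\Delta e(a,b)>0$ for all non-neutral $(a,b)$, and $r(a\sqcap b)<r(a\sqcup b)$ for all neutral $(a,b)$ with $a\ne b$. Then $\omega$ is nondegenerate.
\end{lemma}
\begin{proof}
Let $h(x):=K(e(x_1)+e(x_2))-r(x_1)r(x_2)$, and consider a non-neutral pair $x,x'\in D^2$. If a coordinate is broken, then $\Delta h(x,x')>0$ for large enough $K$. Otherwise, both coordinates are swapping and have different signatures. By symmetry, we may assume $x\sqcap x'=(x_1,x'_2)$ and $x\sqcup x'=(x'_1,x_2)$. Then
\[
  2\Delta h(x,x')=(r(x'_1)-r(x_1))(r(x_2)-r(x'_2))>0.\qedhere
\]
\end{proof}

This covers the classes from the introduction.
\begin{itemize}
\item \emph{Lattices.} Let $r$ be the height and $e:=-3^r$. The non-neutral pairs are the incomparable ones, and their join is higher than both elements.
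\item \emph{Weakly tree-submodular functions.} Let $e$ and $r$ both be the depth. The non-neutral pairs are again the incomparable ones, and the operations strictly reduce their total depth. Stars give the bisubmodular and $k$-submodular functions.
\item \emph{Strongly tree-submodular functions.} Here $a\sqcap b$ and $a\sqcup b$ are the possibly equal middle vertices of the path from $a$ to $b$, and $a\sqcap b$ is the one nearer the root. Let $r$ be the depth and $e:=3^r$. A non-neutral pair has distance at least $2$, so both middle vertices have smaller depth than the deeper endpoint.
\end{itemize}

\section{Proof of Lemma~\ref{lem:lp}}\label{app:lp}

\begin{proof}
Write $[\,\cdot\,]$ for the indicator of a statement. By Farkas' lemma,~\eqref{eq:probe} holds if and only if there are numbers $\lambda(y,x,x')\ge0$ such that for all $y,w\in D^n$,
\[
  \sg\Big(\alpha[w=y]-\nu(w)-\sum_i\ell_{i,y_i}(w)\Big)\ge\sum_{x,x'}\lambda(y,x,x')\Big(\tfrac12[w=x]+\tfrac12[w=x']-\Pr_g[g(x,x')=w]\Big).
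\]
Together with~\eqref{eq:center} and the requirement that $\nu$ is a distribution, this is a linear system in $\nu$, $\ell$ and $\lambda$. It is invariant under the permutations of $[n]$ that preserve the \emph{type} $\mu_i$ of every coordinate. By averaging over this group, it has an invariant solution whenever it has a solution.

There are at most $Q^q$ types. The orbit of a tuple of $j$ points of $D^n$ is determined by its \emph{table}, which counts the coordinates with each type and each column in $D^j$. For $j\le4$, there are at most $(n+1)^{Q^qq^4}$ tables. The orbit of the variable $\ell_{i,a}(w)$ is determined by $\mu_i$, $a$, $w_i$ and the table of $w$. The invariant system therefore has polynomially many variables and constraints.

Its coefficients can be computed in polynomial time. For the right-hand side above, fix $(y,w)$ and group the pairs $(x,x')$ by the table of $(y,w,x,x')$. This table determines both the orbit of $(y,x,x')$ and the expression in parentheses, and the size of each group is a product of multinomial coefficients. The remaining coefficients are entries of $\mu$, sizes of orbits, or sums of at most $n$ terms. So linear programming finds an invariant solution in polynomial time.

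The vector $\ell_{i,a}$ of this solution is constant on the orbits of the permutations in the group that fix $i$. There are polynomially many such orbits, and their sizes are again products of multinomial coefficients. We can thus compute $\|\ell_{i,a}\|_1$ and every entry $\ell_{i,a}(w)$. To sample, we choose an orbit with probability proportional to its total absolute weight, and then a uniform point in it. The same method works for $\nu$. With fair random bits, these samples can be generated up to an exponentially small error in total variation, which a slight increase of $m$ absorbs.
\end{proof}

\end{document}
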